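\documentclass[12pt,twoside]{amsart}
\usepackage{amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}{Question}
\numberwithin{equation}{section}

\newcommand{\BR}{{\bf R}}
\newcommand{\BC}{{\bf C}}
\newcommand{\BH}{{\bf H}}
\newcommand{\cH}{\overline{\bf H}}
\newcommand{\Om}{\Omega}
\newcommand{\ph}{\varphi}
\newcommand{\ep}{\epsilon}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\id}{\mathrm{Id}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newenvironment{Pf}{\medskip\noindent{\bf Proof: }}{$\diamondsuit$\medskip}

\begin{document}
\title[Noncompact automorphism groups]{Domains with noncompact automorphism group, without pseudoconvexity}
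\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the conjecture of Bedford and Pinchuk for bounded domains with real-analytic boundary, in every dimension: if the automorphism group is noncompact, then the domain is biholomorphic to a polynomial ellipsoid. The same holds for smooth boundaries of finite type. We assume neither pseudoconvexity nor any boundary regularity of the automorphisms. The proof produces a parabolic flow, determines its holonomy along distinguished curves in the boundary, and recovers from this holonomy the dilation belonging to an $\mathfrak{sl}_2$--triple.
\end{abstract}
\maketitle

\section{Introduction}

A smoothly bounded domain rarely has a noncompact group of holomorphic automorphisms, and when it does, one expects to be able to write the domain down. The prototype is the theorem of Wong \cite{Wong} and Rosay \cite{Rosay}: if an orbit accumulates at a strictly pseudoconvex boundary point, then the domain is a ball. Further examples appear once the Levi form may degenerate. Bedford and Pinchuk found a family of them, the polynomial ellipsoids, and conjectured that there are no others.

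They proved this for pseudoconvex domains with real-analytic boundary in $\BC^2$ \cite{BP89}, for pseudoconvex domains of finite type and Levi corank at most one \cite{BP91}, and for convex domains of finite type \cite{BP95}. Zimmer \cite{Zimmer} obtained a weighted homogeneous polynomial model for pseudoconvex domains of finite type with at least two orbit accumulation points.

Pseudoconvexity is not part of the conjecture, however, and from dimension three on there are polynomial ellipsoids which are not pseudoconvex. Without it, one loses tautness, plurisubharmonic exhaustions, and the regularity theory of the Bergman kernel. To our knowledge, it has been dispensed with only for Reinhardt domains \cite{FIK} and for real-analytic boundaries in $\BC^2$. The latter result is again due to Bedford and Pinchuk \cite{BP98}, and Verma \cite{Verma} has proved a local version.

Our approach comes from work of \v Cap and Melnick \cite{CM} on parabolic geometries. They complete the isotropy $Z$ of a flow at a higher order fixed point to an $\mathfrak{sl}_2$--triple $Z,A,X$, and use the identity
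\begin{equation}\label{eq.sl2}
e^{tZ}e^{sX}=e^{\frac{s}{1+st}X}\,e^{\log(1+st)A}\,e^{\frac{t}{1+st}Z}.
\end{equation}
It shows that the flow acts by $s\mapsto s/(1+st)$ on certain curves issuing from the fixed point, and that its holonomy along them is a dilation. Invariants of a unipotent flow are thus constrained by the weights of a semisimple element. A hypersurface with degenerate Levi form has no Cartan connection to carry (\ref{eq.sl2}) over from a model. In this article we derive both consequences of (\ref{eq.sl2}) by reflection in the complex time variable, and we use them to classify the domains.

\subsection{Background}

\subsubsection{Domains of finite type}

Throughout, $\Om\subset\BC^N$, with $N=n+1\geq 2$, is a bounded domain with $C^\infty$ boundary $M$. Fix a smooth function $\delta$ with $\Om=\{\delta>0\}$ which is the signed distance near $M$. Put $\theta=2i\,\partial\delta$, so that $\Im\theta=d\delta$.

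The \emph{type} of $p\in M$ is the supremum of $\ord(\delta\circ c)/\ord(c-p)$ over nonconstant holomorphic germs $c:(\BC,0)\to(\BC^N,p)$. The domain has \emph{finite type} if all these suprema are finite. In that case $M$ contains no complex curve, and the types are bounded by an integer $\Delta$ \cite{DA}. Every bounded domain with real-analytic boundary has finite type \cite{DF78}, \cite{DA}.

We write $a\lesssim b$ for $a\leq Cb$, and $a\asymp b$ if also $b\lesssim a$. Constants may depend on a compact set under consideration, but not on an automorphism, an index $k$, or a time parameter. The upper half-plane is $\BH$.

\subsubsection{Automorphisms and the envelope of holomorphy}

We use the following theorems of H.~Cartan \cite{Nar}. The group $G=\Aut(\Om)$ is a Lie group acting properly on $\Om$, and a locally uniform limit of automorphisms either is an automorphism or has values in $M$. In the second case it is constant, if $\Om$ has finite type.

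The Jacobian determinant of a map $g$ is denoted $Jg$. By Hurwitz's theorem, a limit of injective holomorphic maps from a connected $N$--manifold to $\Om$ is injective and open, unless its Jacobian vanishes identically. Being open, it then has values in $\Om$.

The envelope of holomorphy $\widehat\Om$ is the maximal Riemann domain over $\BC^N$ to which all holomorphic functions on $\Om$ continue \cite{JP}. Let $\varrho(x)$ be the radius of the largest schlicht ball about $x\in\widehat\Om$. Then $\varrho$ is bounded, $-\log\varrho$ is plurisubharmonic, and $\varrho\gtrsim\delta$ on $\Om$. Bounded functions extend with the same bound, so for $g\in G$ and $x\in\Om$ the Cauchy estimates give
\begin{equation}\label{eq.cauchy}
\|(dg_x)^{-1}\|\lesssim\varrho(gx)^{-1},\qquad \varrho(gx)^N\lesssim|Jg(x)|\lesssim\varrho(x)^{-N}.
\end{equation}

\subsubsection{Normal coordinates and Segre varieties}\label{sec.normal}

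For $x\in M$, the \emph{formal Segre variety} at $x$ is the formal complex hypersurface
$$\textstyle\sum_\al\partial^\al\delta(x)\,(x'-x)^\al/\al!=0,$$
where only holomorphic derivatives occur. It is independent of the defining function and of holomorphic coordinates. These varieties are therefore permuted by any local automorphism which is a diffeomorphism up to the boundary.

Let $p\in M$ and let $L$ be a positive integer. Truncating the usual normal coordinates \cite[ch.~4]{BER} gives polynomials $(z,w):\BC^N\to\BC^n\times\BC$ with the following properties. They are local coordinates centered at $p$, in which
$$\Om=\{r>0\},\qquad r=\Im w-F(z,\bar z,\Re w),$$
and the Taylor polynomial $\tilde F$ of $F$ of order $3L$ satisfies $\tilde F(z,0,\cdot)=\tilde F(0,\bar z,\cdot)=0$. Put $\tilde r=\Im w-\tilde F$.

For $x=(z,w)$ and $(\chi,\omega)$ near $0$, the implicit function theorem gives
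\begin{equation}\label{eq.unit}
w-\omega-2i\tilde F\big(z,\chi,\tfrac{w+\omega}2\big)=\Upsilon(x,\chi,\omega)\Big(\sum_\al\Theta_\al(x)\chi^\al-\omega\Big).
\end{equation}
All functions here are holomorphic, with $\Upsilon(0)=1$, $\Theta_\al(0)=0$, and $\Theta_0=w$. The Segre variety $\{x':\tilde r(x',\bar x)=0\}$ is the graph $w'=\sum\overline{\Theta_\al(x)}z'^\al$.

\subsection{Polynomial ellipsoids and the main question}

\begin{definition}
Given positive integers $m_1,\dots,m_n$, assign to a multi-index $\al$ the weight $\sum\al_j/m_j$. Let $P(z)=\sum c_{\al\beta}z^\al\bar z^\beta$ be a real polynomial, positive for $z\neq0$, in which every $\al$ and every $\beta$ has weight $1$. The domain
$$\{(z,w)\in\BC^n\times\BC\ :\ |w|^2+P(z)<1\}$$
is called a \emph{polynomial ellipsoid}.
\end{definition}

Such a domain is bounded and has real-analytic boundary. It is the image of $\{(y,\sigma):\Im\sigma>P(y)\}$ under the Cayley transform
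\begin{equation}\label{eq.cayley}
z_j=\Big(\frac{2}{\sigma+i}\Big)^{1/m_j}y_j,\qquad w=\frac{\sigma-i}{\sigma+i},
\end{equation}
so its automorphism group is noncompact. For $P=|z_1|^4-\frac32|z_1z_2|^2+|z_2|^4$, for example, it is not pseudoconvex.

The conjecture of Bedford and Pinchuk, as recorded in \cite{IK97} and \cite{IK99}, says that every smoothly bounded domain with noncompact automorphism group is biholomorphic to a polynomial ellipsoid.

\medskip
{\bf Main Question}: \emph{Does the conjecture hold for all bounded domains with real-analytic boundary, pseudoconvex or not, as it does in $\BC^2$? Does it hold for all smoothly bounded domains of finite type?}

\subsection{Results}

The answer to both questions is yes. Theorem \ref{thm.main} states that \emph{a smoothly bounded domain of finite type in $\BC^{n+1}$ has noncompact automorphism group if and only if it is biholomorphic to a polynomial ellipsoid}. The real-analytic case is corollary \ref{cor.analytic}.

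Section \ref{sec.general} contains the analytic tools. Propositions \ref{prop.psh}--\ref{prop.rescale} take the place of pseudoconvexity. They yield a flow which is defined for all times in $\cH$ and converges to a point $p\in M$. Propositions \ref{prop.holonomy} and \ref{prop.expansion} then describe its orbits in $M$, and they are our substitute for (\ref{eq.sl2}). In section \ref{sec.applications} we build a homogeneous model from these orbits and identify it with $\Om$.

The plan of producing a flow by rescaling and studying it at its fixed point is that of \cite{BP89} and \cite{BP91}. The sources of other ideas are given where they are used. We say nothing about boundaries of infinite type, where the conjecture meets that of Greene and Krantz (see \cite{IK99}). In particular, our method does not decide the following.

\begin{question}
Can a smoothly bounded domain which is neither pseudoconvex nor of finite type have noncompact automorphism group?
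\end{question}

\section{General results}\label{sec.general}

We will use the following \emph{chain inequality}, which is immediate from the sub-mean value property. Let $u<0$ be subharmonic on a domain in $\BR^m$. Let $B_0,\dots,B_l$ be balls whose tenfold enlargements lie in the domain, such that consecutive balls meet and have radii within a factor $2$. Then $\sup_{B_l}u\leq c^l\sup_{B_0}u$, with $c=c(m)>0$.

The first proposition is a version of the theorem of Diederich and Forn\ae ss \cite{DF77} in which $\varrho$ replaces $\delta$; compare also \cite{Har}. It holds for every smoothly bounded domain.

\begin{proposition}\label{prop.psh}\
\begin{enumerate}
\item Let $\frac12<\eta<1$. Each $q\in M$ has a neighborhood $U$ such that $U\cap\Om$ carries a plurisubharmonic function $u$ with $-u\asymp\varrho^\eta$.
\item For some $\eta>0$, there is such a function on all of $\Om$.
\end{enumerate}
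\end{proposition}

\begin{Pf}
(1) Fix $\vartheta\in(\frac\pi2,\frac\pi{2\eta})$. There are $b>0$, a neighborhood $U$ of $q$, and a closed ball $V$ about the outer unit normal at $q$, such that
\begin{equation}\label{eq.cone}
x+\sigma v\in\Om\quad\text{for } x\in U\cap\Om,\ v\in V,\ |\sigma|\leq(2b)^{1/\eta},\ |\arg\sigma|\geq\vartheta.
\end{equation}
Choose $s_0\in(0,b)$ with $\arg(s_0+ib)>\eta\vartheta$. Let $s(x,v)$ be the supremum of those $s\leq s_0$ for which the map
$$\tau\mapsto x+\tau^{1/\eta}v,\qquad\tau\in[0,s]+i[-b,b],$$
has a continuous lift $\Gamma_{x,v}$ to $\widehat\Om$ with $\Gamma_{x,v}(0)=x$. A lift on a compact rectangle persists under small changes of $(x,v)$ and depends holomorphically on them. Thus $s$ is lower semicontinuous. Put $u(x)=-\min_{v\in V}s(x,v)$.

The sectors $|\arg\tau|\geq\eta\vartheta$ of the rectangle lift by (\ref{eq.cone}). On the rest of it $|\tau|\lesssim s$, so this part lifts to the schlicht ball about $x$ when $s$ is a small multiple of $\varrho(x)^\eta$. The lifts agree along rays from $0$. Hence $-u\gtrsim\varrho^\eta$.

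Conversely, let $s<-u(x)$. With (\ref{eq.cone}), we see that the full discs $\{x+\sigma v:|\sigma|\leq s^{1/\eta}\}$, $v\in V$, lift to a compact subset of $\widehat\Om$. The homogeneous terms $h_k$ of the Taylor series at $x$ of any holomorphic function on $\Om$ therefore satisfy $\sup_V|h_k|=O(s^{-k/\eta})$. Polynomials of degree $k$ satisfy $\sup_{|v|\leq1}|h_k|\leq C^k\sup_V|h_k|$, with $C$ depending only on $V$. So $\varrho(x)\geq s^{1/\eta}/C$, and $-u\asymp\varrho^\eta$.

It remains to see that each $-s(\cdot,v)$ is plurisubharmonic. Otherwise there are a complex line $x(\la)$, a holomorphic polynomial $h$, and $c>0$ with
$$s(x(\la),v)\geq\Re h(\la)+c|\la|^2$$
near $0$, with equality at $0$. The mean value property forces $s_1=s(x(0),v)<s_0$. The lift does not continue across the side $\Re\tau=s_1$, so this side has a point $\tau_1$ with $\varrho(\Gamma_{x(0),v}(\tau_1-t))\to0$ as $t\downarrow0$. By the choice of $s_0$, we have $|\Im\tau_1|<b$. On a small fixed disc in $\la$, consider the holomorphic maps
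$$\la\mapsto\Gamma_{x(\la),v}\big(\tau_1-t+h(\la)-h(0)\big).$$
As $t\downarrow0$, their boundary values stay in a compact subset of $\widehat\Om$, while $\varrho\to0$ at their centers. This contradicts the plurisubharmonicity of $-\log\varrho$.

(2) Cover $\overline\Om$ by finitely many sets $U_j$ with functions $u_j$ as in (1), for $\eta=2/3$; on sets relatively compact in $\Om$ take $u_j=-1$. Then $|\log(u_j/u_l)|<C$ on overlaps. Choose nonnegative $\chi_j\in C_c^\infty(U_j)$ with $\max_j\chi_j>C$ on $\overline\Om$. Choose $C'$ so that all $\psi_j=\chi_j+C'|x|^2$ are strictly plurisubharmonic.

For small $a>0$, both $-e^{-2a\psi_j}$ and $-(-u_j)^{2a}$ are plurisubharmonic on $U_j\cap\Om$. Since $-\sqrt{st}$ is convex and increasing for $s,t<0$, so is $-(-u_j)^ae^{-a\psi_j}$. Where $\chi_j=0$, this function is exceeded by one with another index. The maximum over $j$ is thus plurisubharmonic on $\Om$, and it is comparable to $-\varrho^{2a/3}$.
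\end{Pf}

\emph{From now on $\Om$ has finite type.} The next proposition says that discs close to the boundary are small. The algebra in its proof is D'Angelo's \cite{DA}; Edigarian \cite{Edi} combines it with similar coefficient estimates on pseudoconvex domains.

\begin{proposition}\label{prop.disc}
There is $\gamma\in(0,\frac12]$ such that $|c'(0)|\lesssim\ep^\gamma$ for every holomorphic map $c$ from the unit disc to $\Om$ with $\delta\circ c\leq\ep$.
\end{proposition}

\begin{Pf}
Let $k=\Delta^N$. Call a real polynomial $R$ on $\BC^N$, of degree at most $2k$ and with $R(0)=0$, \emph{bad} if $\ord(R\circ c)>2k$ for some holomorphic germ $c$ with $c(0)=0$ and $c'(0)\neq0$. We claim that the Taylor polynomial of $\delta$ at a point of $M$ is not a limit of bad polynomials.

Write $R=2\Re h+|h_+|^2-|h_-|^2$, where $h$ and the vectors $h_\pm$ are holomorphic polynomials which vanish at $0$ and depend continuously on $R$. For a unitary matrix $S$, let $I(R,S)$ be the ideal of germs generated by $h$ and $h_+-Sh_-$. If $R$ is bad, then the first $k$ Taylor coefficients of $h_+\circ c$ and of $h_-\circ c$ have the same Gram matrix. So some $I(R,S)$ vanishes to order $k+1$ along $c$, whence
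$$\dim\mathcal O/(I(R,S)+\mathfrak m^{k+1})\geq k+1.$$
This condition on $(R,S)$ is closed, and $S$ ranges over a compact group. On the other hand, $R$ vanishes along any curve at least to the order of $I(R,S)$. If $R$ is a Taylor polynomial of $\delta$ on $M$, the normalized order of contact of $I(R,S)$ with curves is therefore at most $\Delta$. By \cite[thm 2.7]{DA}, such an ideal has colength at most $\Delta^N=k$. The claim follows.

The Taylor polynomials of $\delta-\delta(x)$ at points $x$ near $M$ thus lie in a compact semialgebraic set $\mathcal R$ without bad elements. The $2k$--jets of our discs lie in a compact ball. On the product of these two sets, vanishing of the $2k$--jet of $R\circ(c-c(0))$ implies $c'(0)=0$. By the \L ojasiewicz inequality, $|c'(0)|$ is bounded by a multiple of a positive power of the norm of this jet. Finally, $\delta\circ c$ is bounded in $C^{4k}$ near $0$, so by interpolation its derivatives of order at most $2k$ at $0$ are $O(\ep^{1/2})$.
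\end{Pf}

Fix a closed ball $B\subset\Om$ with center $x_0$, and put $\ep(g)=\min_B\delta\circ g$ for $g\in G$. The following proof adapts the argument by which H.~Cartan produces vector fields from maps near the identity \cite{Nar}.

\begin{proposition}\label{prop.rescale}\
\begin{enumerate}
\item Let $g_k\in G$ converge to a point of $M$. Put $\ep_k=\ep(g_k)$, and let $T_k$ be the constant vector field with $iT_k=\nabla\delta(g_kx_0)$. Then a subsequence of $Z_k=\ep_k\,g_k^*T_k$ converges to a holomorphic vector field $Z\not\equiv0$.
\item On each compact subset of $\Om$, all $g\in G$ satisfy
$$\delta\circ g\gtrsim\ep(g),\qquad\|dg\|\lesssim\ep(g)^\gamma.$$
In particular, a change of $B$ changes $\ep$ by a bounded factor.
\end{enumerate}
\end{proposition}

\begin{Pf}
The flow of $Z_k$ is
\begin{equation}\label{eq.approx}
\ph_k^\zeta(x)=g_k^{-1}\big(g_k(x)+\zeta\ep_kT_k\big).
\end{equation}
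Because $iT_k$ points inward, $\ph_k^{is}$ is defined for $0\leq s\leq1$ on any compact set $K$, once $k$ is large. By (\ref{eq.cauchy}), the $Z_k$ are bounded on $B$. So $\ph_k^{is}\to\id$ near $x_0$ as $s\to0$, uniformly in $k$. By Vitali's theorem, there is $s_0>0$ with $\|d\ph_k^{is}-\id\|\leq\frac12$ on $K$ for $s\leq s_0$ and $k$ large. The identity
$$\ph_k^{is_0}(x)-x=\Big(\int_0^{s_0}(d\ph_k^{is})_x\,ds\Big)\,iZ_k(x)$$
now bounds $Z_k$ on $K$. Pass to a subsequence with limit $Z$.

If $Z\equiv0$, then the flow starting in $B$ eventually exists up to time $-2i$. This gives $\delta\circ g_k\geq(2-o(1))\ep_k$ on $B$, which is absurd. Thus (1) holds.

Likewise, the flow starting in $K$ exists for $\zeta$ in a fixed disc, so $\delta\circ g_k\gtrsim\ep_k$ on $K$. On compact subsets of $\{Z\neq0\}$, (\ref{eq.cauchy}) gives $\delta\circ g_k\lesssim\ep_k$, and proposition \ref{prop.disc} gives $\|dg_k\|\lesssim\ep_k^\gamma$. The last bound extends across the zeros of $Z$ by the maximum principle. Every sequence in $G$ has a subsequence which either converges in $G$ or is of the kind just treated, so (2) follows.
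\end{Pf}

\emph{For the rest of this section, $G$ is noncompact.} The important point in the next statement is the lower bound, which rules out exponential contraction in imaginary time.

\begin{proposition}\label{prop.flow}
There is a holomorphic vector field $Z\not\equiv0$ whose flow $\ph^\zeta:\Om\to\Om$ is defined for all $\zeta\in\cH$, and satisfies
\begin{equation}\label{eq.jac}
|J\ph^\zeta|\gtrsim|\zeta+i|^{-C}
\end{equation}
on each compact subset of $\Om$.
\end{proposition}

\begin{Pf}
Take $g_k$ and $Z$ as in proposition \ref{prop.rescale}, and put $S_k=\ep_k^{-\gamma/2}$. For $|x-g_kx_0|\lesssim\ep_k^\gamma$ and $|\zeta|\leq2S_k$, Taylor's formula gives
\begin{equation}\label{eq.taylor}
\delta(x+\zeta\ep_kT_k)=\delta(x)+\ep_k(\Im\zeta+o(1)).
\end{equation}
So for each compact $K$ there is $c>0$ such that (\ref{eq.approx}) is defined on $K$ for $\Im\zeta\geq-c$ and $|\zeta|\leq2S_k$, once $k$ is large. These maps converge on a connected neighborhood of $\Om\times\cH$. By Hurwitz's theorem, the Jacobian in $x$ of the limit has no zeros. The limit therefore has values in $\Om$, and it is the flow of $Z$. In particular, $\ph^t\in G$ for real $t$.

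Next we show that $\ph_k^t$ stays close to $G$ for real $|t|\leq S_k$. The function
$$d_k(t)=\inf_{g\in G}\ \sup_B|g\circ\ph_k^t-\id|$$
is continuous and vanishes at $0$. Fix a small $a>0$, and suppose that $d_k(t_k)=a$ with $|t_k|\leq S_k$ for infinitely many $k$. Choose $h_k\in G$ so that $\psi_k=h_k\circ\ph_k^{t_k}$ is within $2a$ of the identity on $B$. A subsequence converges to a map $\psi$ with $J\psi(x_0)\neq0$, so $\psi$ maps $\Om$ injectively into $\Om$.

The automorphisms $g_k'=g_kh_k^{-1}$ satisfy $g_k'\circ\psi_k=g_k+t_k\ep_kT_k$. By (\ref{eq.taylor}) and proposition \ref{prop.rescale} (2), we get $\ep(g_k')\asymp\ep_k$. Hence $\delta\circ g_k'\gtrsim\ep_k$ and $|g_k'-g_kx_0|\lesssim\ep_k^\gamma$ on compact sets. By (\ref{eq.taylor}) again, $g_k^{-1}\circ(g_k'-t_k\ep_kT_k)$ is eventually defined on each compact set. A limit of these maps is a left inverse of $\psi$, so it too maps $\Om$ injectively into $\Om$. Thus $\psi\in G$, and $d_k(t_k)\to0$, a contradiction.

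Consequently $d_k<a$ on $[-S_k,S_k]$ for large $k$. With (\ref{eq.cauchy}), this yields
$$|J\ph_k^t(x_0)|\gtrsim\varrho(\ph_k^tx_0)^N\qquad\text{for }t\in[-S_k,S_k].$$
On the whole half-disc $\{\zeta\in\cH:|\zeta|\leq S_k\}$, we have the weaker estimate
$$|J\ph_k^\zeta(x_0)|=\frac{|Jg_k(x_0)|}{|Jg_k(\ph_k^\zeta x_0)|}\gtrsim\ep_k^N\varrho(\ph_k^\zeta x_0)^N.$$
Let $u$ be as in proposition \ref{prop.psh} (2). The subharmonic function $u(\ph_k^\zeta x_0)$ is bounded above by a negative constant on a fixed disc about $0$. A chain of $O(\log|\zeta+2i|)$ discs joins this disc to $\zeta$, so $\varrho(\ph_k^\zeta x_0)\gtrsim|\zeta+i|^{-C}$ on the half-disc.

For suitable $C$, the harmonic function
$$-\log|J\ph_k^\zeta(x_0)|-C\log|\zeta+i|-C$$
is therefore nonpositive on the diameter and at most $N\log(1/\ep_k)$ on the semicircle. At a fixed $\zeta$, the semicircle has harmonic measure $O(1/S_k)$. Letting $k\to\infty$ gives (\ref{eq.jac}) at $x_0$. Since $J\ph^\zeta$ is locally bounded and has no zeros, Harnack's inequality extends the estimate to compact sets.
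\end{Pf}

\begin{proposition}\label{prop.limit}
We have $\int_\BR|J\ph^t(x_0)|^2\,dt<\infty$. There are $p\in M$ and $\beta>0$ with
\begin{equation}\label{eq.horo}
|\ph^\zeta(x)-p|\lesssim(\Im\zeta)^{-\beta}\qquad\text{for all }x\in\Om.
\end{equation}
Moreover, $\ph^\zeta\to p$ locally uniformly as $\zeta\to\infty$ in $\cH$.
\end{proposition}

\begin{Pf}
The Cauchy estimate in $\zeta$ gives
\begin{equation}\label{eq.Zsmall}
|Z(\ph^\zeta x)|=|d\ph^\zeta_xZ(x)|\lesssim1/\Im\zeta\qquad\text{for all }x\in\Om.
\end{equation}
Hence $J\ph^{is}(x)\to0$ as $s\to\infty$, wherever $Z(x)\neq0$. By (\ref{eq.jac}) and the Phragm\'en--Lindel\"of principle, $1/J\ph^t(x)$ cannot be bounded on $\BR$. So $\{\ph^t\}$ is not relatively compact in $G$, and $t\mapsto\ph^t$ is proper. The time any orbit spends in $B$ is then uniformly bounded. Thus $\int\operatorname{vol}(\ph^tB)\,dt\lesssim\operatorname{vol}(\Om)$, and the sub-mean value property gives the first claim.

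Now let $x\in\Om$ be at distance $d$ from $M$. For a small constant $c$ and $|t|\,|Z(x)|\leq cd^2$, the Cauchy estimates show that $\ph^t$ maps the ball $B(x,cd^2)$ into $B(x,d/2)$. Apply the chain inequality to $u\circ\ph^t$, using $O(1+|\log d|)$ balls from $B(x,cd^2)$ to $x_0$. With (\ref{eq.cauchy}), it gives $|J\ph^t(x_0)|\gtrsim d^C$ for all these $t$. By the first claim, $|Z(x)|\gtrsim\delta(x)^{C'}$.

Together with (\ref{eq.Zsmall}), this gives $\delta(\ph^\zeta x)\lesssim(\Im\zeta)^{-1/C'}$. Apply proposition \ref{prop.disc} on the disc of radius $\frac12\Im\zeta$ about $\zeta$, to get $|\partial_\zeta\ph^\zeta(x)|\lesssim(\Im\zeta)^{-1-\beta}$ with $\beta=\gamma/C'$. So $\ph^{is}$ converges uniformly to a holomorphic map into $M$, which is a constant $p$, and (\ref{eq.horo}) follows.

Every limit of $\ph^t$ as $t\to\pm\infty$ is constant. Evaluating at $\ph^{is}(x_0)$ for large $s$ shows that the constant is $p$. This and (\ref{eq.horo}) give the last claim.
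\end{Pf}

\subsection*{Distinguished curves}

We need regularity of the flow on only one small piece of the boundary. Here the failure of pseudoconvexity is an advantage.

\begin{lemma}\label{lem.piece}
There are a relatively open set $U\subset\overline\Om$, with $E=U\cap M$ nonempty, and a compact set $K\subset\Om$, with the following properties.
\begin{enumerate}
\item The flow extends smoothly to $U\times\cH$, and each of its derivatives is bounded there.
\item For each of $|\ph^\zeta-p|$, $\|d\ph^\zeta\|$, and $1/|J\ph^\zeta|$, the supremum over $U$ is at most a constant times the supremum over $K$.
\item $\theta(Z)>0$ on $E$.
\end{enumerate}
\end{lemma}

\begin{Pf}
Wherever the flow extends smoothly, $\ph^t$ maps $M$ to $M$ and $\ph^{is}$ maps $M$ to $\overline\Om$, so $\theta(Z)\geq0$. The field $Z$ cannot vanish on an open subset of $M$. Neither can $\theta(Z)$, since $M$ contains no complex orbit. So (3) holds on an open dense subset of any such piece of $M$.

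If $\Om$ is not pseudoconvex, choose a point where the Levi form has a negative eigenvalue. A Hartogs figure extends all holomorphic functions on $\Om$ to a fixed ball about this point, where they are bounded by their maxima on a fixed compact $K\subset\Om$. This gives (1) and (2).

If $\Om$ is pseudoconvex, we use \cite{Cat} and \cite{BL}: the Bergman kernel $\mathcal K$ is smooth on $\overline\Om\times\Om$, and suitable quotients $\mathcal K(\cdot,b_j)/\mathcal K(\cdot,b_0)$ are smooth coordinates near any given boundary point. The rule
$$\mathcal K(\ph^tx,b)\,J\ph^t(x)=\mathcal K(x,\ph^{-t}b)\,\overline{J\ph^{-t}(b)}$$
shows that the $Z$--derivatives of these quotients are smooth. So $Z$ is smooth on $\overline\Om$, and $Z(p)=0$ by (\ref{eq.Zsmall}). Each $\ph^\zeta$ is then the restriction of a diffeomorphism of $\BC^N$ fixing $p$. Near a point where $\theta(Z)>0$, choose $U$ and $s>0$ with $K=\ph^{is}(\overline U)\subset\Om$. Now (1) and (2) follow from $\ph^\zeta=(\ph^{is})^{-1}\circ\ph^\zeta\circ\ph^{is}$.
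\end{Pf}

We will shrink $E$ freely, and we keep it connected. For $x\in E$, write $x_\zeta=\ph^\zeta(x)$. The curve $t\mapsto x_t$ lies in $M$ and tends to $p$ at both ends. It bounds the holomorphic disc $\{x_\zeta:\zeta\in\BH\}\subset\Om$. For a holomorphic vector field $T$ near $p$ with $\theta_p(T)>0$, and for large $\zeta\in\cH$, define
$$\kappa_x(\zeta)=\theta_x\big((d\ph^\zeta_x)^{-1}T(x_\zeta)\big).$$
This function measures the holonomy transverse to the complex tangent space. The next proposition recovers the factor $(1+st)^2$ predicted by (\ref{eq.sl2}). The mechanism is that the conormal of $M$ extends holomorphically over the disc, as for Lempert's stationary discs \cite{Lem}.

\begin{proposition}\label{prop.holonomy}
Uniformly for $x\in E$, as $\zeta\to\infty$ in $\cH$ and $t\to\pm\infty$,
$$|\kappa_x(\zeta)|=|\zeta|^{2+o(1)},\qquad\theta(\dot x_t)=|t|^{-2+o(1)}.$$
Furthermore, $|x_\zeta-p|\lesssim|\zeta|^{-\nu}$ for some $\nu>0$.
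\end{proposition}

\begin{Pf}
For real $t$, the form $(\ph^t)^*\theta$ is a positive multiple of $\theta$ at $x$. Hence
\begin{equation}\label{eq.kappa}
\kappa_x(t)=\theta_x(Z)\,\theta_{x_t}(T)/\theta(\dot x_t).
\end{equation}
So $\arg\kappa_x(t)=\arg\theta_{x_t}(T)$ is uniformly Lipschitz and tends to $0$.

Given $a>0$, cut this argument off to obtain a Lipschitz function on $\BR$ which is bounded by $a$ and unchanged for $|t|\geq R$. Let $\chi_x$ be holomorphic on $\BH$, with the Poisson integral of this function as imaginary part, and with $\Re\chi_x(i)=0$. Then $|\chi_x'|\leq2a/\Im\zeta$, and $|\chi_x'|\lesssim1+|\log\Im\zeta|$ near $\BR$. So $\chi_x$ is continuous on $\cH$, and $|\chi_x(\zeta)|\leq4a\log|\zeta|+C$ for large $\zeta$.

The function $\kappa_xe^{-\chi_x}$ is positive on both real rays, and it has polynomial growth by (\ref{eq.jac}). By Schwarz reflection it is meromorphic at $\infty$, hence asymptotic to $c(x)\zeta^k$ with $c(x)\neq0$. Positivity on both rays makes $k$ even. We show that $k=2$ when $a$ is small.

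By lemma \ref{lem.piece}, proposition \ref{prop.rescale}, and (\ref{eq.cauchy}),
$$\theta(\dot x_t)\lesssim\ep(\ph^t)^\gamma\lesssim|J\ph^t(x_0)|^{\gamma/N}.$$
So $|\kappa_x(t)|^{-2N/\gamma}$ is integrable at infinity, which forces $k>0$.

For the upper bound, take $u$ near $p$ as in proposition \ref{prop.psh} (1), with $\eta=2/3$. Hopf's lemma in the variable $-1/\zeta$ gives $-u(x_{t+i})\gtrsim t^{-2}$. Since $x_{t+i}=\ph^t(x_i)$, we obtain from (\ref{eq.cauchy})
\begin{equation}\label{eq.upper}
|\kappa_x(t+i)|\lesssim1/\varrho(x_{t+i})\lesssim|t|^3.
\end{equation}
Thus $k=2$ for every $x$. The functions $\zeta^{-2}\kappa_xe^{-\chi_x}$ are holomorphic and nonzero at $\infty$. They depend continuously on $x$ on the circle $|\zeta|=2R$, hence also outside it. This gives the uniformity, and the first two assertions follow.

The first inequality in (\ref{eq.upper}) now gives $\ep(\ph^t)\lesssim\varrho(x_{t+i})\lesssim1/|t|$. So $\|d\ph^\zeta\|\lesssim|\zeta|^{-\gamma}$ on $K$, first for real $\zeta$, and then on $\cH$ by Phragm\'en--Lindel\"of. Integrate from $\zeta$ to $\zeta+i|\zeta|^{\gamma/2}$ and apply (\ref{eq.horo}). This bounds $|\ph^\zeta-p|$ by a negative power of $|\zeta|$ on $K$, and therefore on $E$.
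\end{Pf}

Take $\nu\leq1$, and fix $L\geq\Delta$ with $\nu L\geq11$. We use the corresponding normal coordinates at $p$, and write $x_\zeta=(z_\zeta,w_\zeta)$. The next proof is an approximate form, in the time variable, of the reflection principle for Segre varieties of Webster \cite{Web} and Diederich--Webster \cite{DW}.

\begin{proposition}\label{prop.expansion}
Uniformly for $x\in E$, as $\zeta\to\infty$ in $\cH$:
\begin{enumerate}
\item For $|\al|\leq L$, there are continuous functions $a_\al,b_\al$ on $E$ with
\begin{gather*}
\Theta_\al(x_\zeta)=a_\al(x)\zeta^{-1}+b_\al(x)\zeta^{-2}+O(|\zeta|^{-3}),\\
\partial_\zeta\Theta_\al(x_\zeta)=-a_\al(x)\zeta^{-2}+O(|\zeta|^{-3}).
\end{gather*}
\item After multiplying $Z$ by a positive constant, $a_0=-1$. With $W=b_0$,
$$w_\zeta=-\frac1{\zeta+W(x)}+O(|\zeta|^{-3}).$$
\end{enumerate}
\end{proposition}

Thus, to third order, the flow acts on the parameter $s=-w$ of each curve by $s\mapsto s/(1+st)$.

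\begin{Pf}
(1) Parametrize the formal Segre variety at $x$, and compose with the Taylor series of $\ph^\zeta$ at $x$. This gives a formal hypersurface through $x_\zeta$, whose coefficients are bounded and holomorphic in $\zeta$, and continuous up to $\BR$. Its projection to the $z$--space has Jacobian comparable in modulus to $J\ph^\zeta(x)\,\kappa_x(\zeta)$, where $T=\partial_w$. By (\ref{eq.jac}) and proposition \ref{prop.holonomy}, this is $\gtrsim|\zeta|^{-C}$ for $|\zeta|\geq R$.

The hypersurface is therefore a formal graph over $z$. Take the Taylor polynomial of order $2L$ at $z_\zeta$ of the graphing function, and write it as $\sum c_\al(\zeta)z^\al$. The $c_\al$ are holomorphic, continuous up to $\BR$, and of polynomial growth.

For real $t$, our hypersurface is the formal Segre variety at $x_t$. The $2L$--jets of $r$ and $\tilde r$ at $x_t$ differ by $O(|x_t-p|^{L+1})$. So do the $2L$--jets at $z_t$ of the graphing function and of $\sum\overline{\Theta_\al(x_t)}z^\al$. Taylor's formula now gives
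$$j(t):=\Theta_\al(x_t)-\overline{c_\al(t)}=O(|x_t-p|^{L+1})=O(|t|^{-11}),\qquad|\al|\leq L.$$

Define $h(\zeta)$, for $|\zeta|>R$, to be $\Theta_\al(x_\zeta)$ above the real axis and $\overline{c_\al(\bar\zeta)}$ below it. The Cauchy integral
$$\mathcal C(\zeta)=\frac1{2\pi i}\int_{|t|\geq R}\frac{j(t)\,dt}{t-\zeta}$$
has the same distributional $\bar\partial$ as $h$, so $h-\mathcal C$ is holomorphic for $|\zeta|>R$. It has polynomial growth, by the mean value property on unit discs, and it tends to $0$ along $i\BR_+$. So it is holomorphic at $\infty$ and vanishes there.

Expanding the Cauchy kernel writes $\mathcal C$ as a polynomial in $1/\zeta$ without constant term, plus
$$\frac{\zeta^{-9}}{2\pi i}\int_{|t|\geq R}\frac{t^9j(t)\,dt}{t-\zeta}.$$
This remainder and its derivative are $O(|\zeta|^{-3})$ where $\Im\zeta\geq|\zeta|^{-3}$. That proves (1) in this region. The first two derivatives of $\Theta_\al(x_\zeta)$ are bounded, so (1) holds on all of $\cH$. All bounds are uniform in $x$.

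(2) Since $\tilde r(x_t)=O(|t|^{-3})$, equation (\ref{eq.unit}) gives
\begin{equation}\label{eq.onM}
w_t-\bar w_t=\sum_{0<|\al|\leq L}\overline{\Theta_\al(x_t)}\,z_t^\al+O(|t|^{-3}).
\end{equation}
The right side is $o(1/t)$, so $a_0$ is real. For small $s_0$, the pairs $(x,s)$ are coordinates on the open set
$$\Om_0=\{x_{is}\ :\ x\in E,\ 0<s<s_0\}.$$
The holomorphic functions $\zeta\,\Theta_\al\circ\ph^\zeta$ converge uniformly on $\Om_0$, with limit $a_\al(x)$ at $x_{is}$. So $a_0$ is constant.

Applying $\partial$ to (\ref{eq.unit}) with $(\chi,\omega)=(\bar z,\bar w)$, and using (1), we find
$$2i\,\partial r(\dot x_t)=-(1+o(1))\,a_0t^{-2}+O(|t|^{-2-\nu}).$$
The left side is positive and comparable to $\theta(\dot x_t)=|t|^{-2+o(1)}$. Hence $a_0<0$, and (2) follows.
\end{Pf}

\section{Applications}\label{sec.applications}

\subsection{Domains of finite type}

\begin{theorem}\label{thm.main}
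Let $\Om\subset\BC^{n+1}$ be a bounded domain with $C^\infty$ boundary of finite type, not necessarily pseudoconvex. Then $\Aut(\Om)$ is noncompact if and only if $\Om$ is biholomorphic to a polynomial ellipsoid.
\end{theorem}

One direction was noted after (\ref{eq.cayley}). For the other, we keep the notation of section \ref{sec.general}. We first embed a dense part of a homogeneous model into $\Om$, in proposition \ref{prop.embed}, and then extend the embedding to a biholomorphism, in proposition \ref{prop.global}.

\subsubsection{The cone at the fixed point}

We begin with the algebra. Write $\tilde F(z,\bar z,0)=\sum c_{\al\beta}z^\al\bar z^\beta$. Diagonalize the Hermitian matrix $(c_{\al\beta})_{|\al|,|\beta|\leq L}$ and discard its kernel. This gives a polynomial map $f:\BC^n\to\BC^m$ with $f(0)=0$ and a Hermitian form $H$, possibly indefinite, such that
\begin{equation}\label{eq.F}
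F=H(f(z))+(\Re w)\,F_1(z,\bar z)+O(|z|^{L+1})+o(|\Re w|^2).
\end{equation}
Here $F_1$ is a real polynomial without pure terms. The components of $f$ span the same space as the polynomials $\sum_{|\al|\leq L}c_{\al\beta}z^\al$, $|\beta|\leq L$.

\begin{lemma}\label{lem.f}\
\begin{enumerate}
\item Modulo $(z)^{L+1}$, the ideals $(w,f)$ and $(\Theta_\al:|\al|\leq L)$ coincide.
\item Every nonconstant germ $c:(\BC,0)\to(\BC^n,0)$ satisfies $2\ord(f\circ c)\leq\Delta\ord c$. In particular, $f$ is finite at $0$.
\end{enumerate}
\end{lemma}

\begin{Pf}
For (1), put $\omega=0$ in (\ref{eq.unit}). Multiplying a power series in $\chi$ by a unit does not change the ideal generated by its coefficients of degree at most $L$.

For (2), by (\ref{eq.F}) the function $r$ vanishes along $(c,0)$ to order at least $\min\{2\ord(f\circ c),(L+1)\ord c\}$. This order is at most $\Delta\ord c$, and $L\geq\Delta$.
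\end{Pf}

The image of the germ $f$ has an $n$--dimensional tangent cone. Choose a linear map $\ell:\BC^m\to\BC^n$ whose kernel meets this cone only at $0$. Then $\ell$ is finite on the cone, and $|f|\lesssim|\ell f|$ near $0$. So $\ell f$ is a branched covering, of some degree $d_0$, of a ball $V$ about $0$, and $0$ is the only point over $0$. It is unbranched outside the zeros of a holomorphic function $\tilde Q\not\equiv0$ with $\tilde Q(0)=0$. Let $Q$ be the lowest homogeneous part of $\tilde Q$, let $e=\deg Q\geq1$, and put $d=d_0!$.

Consider the open set
$$\mathcal N=\{(\xi,\tau)\in\BC^n\times\BC\ :\ \tau^d\xi\in V,\ \tau^{-de}\tilde Q(\tau^d\xi)\neq0\},$$
which meets $\{\tau=0\}$ in $\{Q\neq0\}$. The equation $\ell f(z)=\tau^d\xi$ defines an unbranched covering of $\mathcal N\setminus\{\tau=0\}$. Its monodromy around $\tau=0$ is a $d$th power, hence trivial. It therefore extends to an unbranched covering of $\mathcal N$. The locally bounded functions $z$ and $\tau^{-d}f(z)$ extend holomorphically, and so does the action $\la\cdot(z,\xi,\tau)=(z,\la^d\xi,\tau/\la)$ of $\BC^*$.

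Let $Y^\circ$ be a component of the part over $\tau=0$; the next lemma selects one. Then $\xi:Y^\circ\to\{Q\neq0\}$ is a finite covering, and $\BC^*$ acts on $Y^\circ$. We have obtained a holomorphic map $z(y,\tau)$ near $Y^\circ\times\{0\}$, which is injective in $y$ on compact sets for small $\tau\neq0$. It satisfies
\begin{equation}\label{eq.chart}
z(\la\cdot y,\tau)=z(y,\la\tau),\quad f(z(y,\tau))=\tau^d\big(a(y)+O(\tau)\big),\quad z(y,\tau)=O(|\tau|^{2d/\Delta}),
\end{equation}
where the last estimate comes from lemma \ref{lem.f} (2). Here $a$ is holomorphic, $\ell a=\xi$, $|a|\asymp|\xi|$, and $a(\la\cdot y)=\la^da(y)$. Put
$$P=H(a),\qquad D^\circ=\{(y,\sigma)\in Y^\circ\times\BC\ :\ \Im\sigma>P(y)\}.$$

\subsubsection{The holonomy is a dilation}

We use the principal branch of $\zeta^{-1/d}$ on $\cH\setminus\{0\}$.

\begin{lemma}\label{lem.dilation}
After shrinking $E$, and for a suitable choice of $Y^\circ$:
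\begin{enumerate}
\item $z_\zeta=z(y_\zeta(x),\zeta^{-1/d})$, where $y_\zeta$ converges uniformly, as $\zeta\to\infty$ in $\cH$, to a map $y:E\to Y^\circ$ with open image.
\item $F_1(z(y,\tau),\overline{z(y,\tau)})=O(|\tau|^{d+1})$, locally uniformly on $Y^\circ$.
\item $\Im W=P\circ y$ on $E$.
\end{enumerate}
\end{lemma}

\begin{Pf}
(1) By lemma \ref{lem.f} (1) and proposition \ref{prop.expansion}, $\zeta f(z_\zeta)$ converges uniformly to a point $\hat a(x)$ of the tangent cone, and each $a_\al$ is an affine function of $\hat a$. The formulas
$$\hat a(x_{is})=\hat a(x),\qquad W(x_{is})=W(x)+is$$
define holomorphic maps on $\Om_0$, namely the limits of $\zeta f\circ z\circ\ph^\zeta$ and $-1/(w\circ\ph^\zeta)-\zeta$. We claim that $(\ell\hat a,W)$ has discrete fibers.

Comparing terms of order $t^{-2}$ in (\ref{eq.onM}) gives
$$\zeta\sum_{0<|\al|\leq L}\overline{a_\al(x)}\,z_\zeta^\al\ \longrightarrow\ 2i\Im W(x)$$
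on both real rays. By Phragm\'en--Lindel\"of, this holds boundedly as $\zeta\to\infty$ in $\cH$. So on $\Om_0$ the functions $t\sum\bar a_\al\,(z\circ\ph^t)^\al$ converge boundedly to $2i(\Im W-s)$.

Suppose that $\ell\hat a$ and $W$ are constant on a connected complex curve in $\Om_0$. Then $\hat a$ and the $a_\al$ are constant on it. So the real function $\Im W-s$ is holomorphic on the curve, and $s$ is constant there. The curve thus lies in some $\ph^{is}(E)$. As $d\ph^{is}$ is complex linear, $E$ contains a complex curve, a contradiction. This proves the claim.

Consequently $\ell\hat a:E\to\BC^n$ is open. Shrink $E$ so that its image lies in a small closed ball in $\{Q\neq0\}$. For large $\zeta$, the points $(z_\zeta,\zeta\,\ell f(z_\zeta),\zeta^{-1/d})$ lie in our covering of $\mathcal N$. By continuity they lie in a single sheet, and (1) follows.

(2) and (3). Since $F_1$ has no pure terms,
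$$F_1(z(y,\tau),\overline{z(y,\tau)})=\sum_{j,k\geq1}B_{jk}(y)\,\tau^j\bar\tau^k.$$
The $B_{jk}$ are real-analytic and satisfy $B_{jk}(\la\cdot y)=\la^j\bar\la^kB_{jk}(y)$. So the nonzero ones are linearly independent on every open subset of $Y^\circ$.

Multiply the equation $r(x_t)=0$ by $t^2$. By (\ref{eq.F}) and proposition \ref{prop.expansion} (2),
\begin{equation}\label{eq.twoends}
t\,F_1(z_t,\bar z_t)\longrightarrow P(y(x))-\Im W(x)\qquad\text{as }t\to\pm\infty.
\end{equation}
Boundedness as $t\to+\infty$ forces $B_{jk}=0$ for $j+k<d$. Equality of the two limits then says that
$$\sum_{j+k=d}\big(1+e^{-i\pi(j-k)/d}\big)B_{jk}=0$$
on $y(E)$. No coefficient vanishes, because $|j-k|<d$. This proves (2), and (\ref{eq.twoends}) gives (3).
\end{Pf}

Now we can translate this into a statement about $\Om$.

\begin{proposition}\label{prop.embed}
There is an injective holomorphic map $\Psi:D^\circ\to\Om$ with $\Psi(y,\sigma+\zeta)=\ph^\zeta\Psi(y,\sigma)$ for $\zeta\in\cH$. Locally uniformly on $D^\circ$, as $t\to+\infty$,
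\begin{equation}\label{eq.limits}
t\,f\circ z\circ\ph^t\Psi\to a,\qquad t\,w\circ\ph^t\Psi\to-1,\qquad t^2\,r\circ\ph^t\Psi\to\Im\sigma-P.
\end{equation}
\end{proposition}

\begin{Pf}
For $t>0$, define in normal coordinates
$$\iota_t(y,\sigma)=\Big(z(y,t^{-1/d}),\,-\frac1{t+\sigma}\Big).$$
By (\ref{eq.F}), (\ref{eq.chart}), and lemma \ref{lem.dilation} (2), we have $t^2\,r\circ\iota_t\to\Im\sigma-P$ locally uniformly. So $\Psi_t=\ph^{-t}\circ\iota_t$ is eventually defined and injective on each compact subset of the connected manifold $D^\circ$.

By lemma \ref{lem.dilation}, $\Psi_t^{-1}$ converges on $\Om_0$ to the open map $x_{is}\mapsto(y(x),W(x)+is)$ into $D^\circ$. Every limit of the bounded maps $\Psi_t$ is a left inverse of this map. Hence $\Psi_t$ converges, and by Hurwitz's theorem the limit $\Psi$ is injective with values in $\Om$. It relates $\partial_\sigma$ to $Z$ on an open set, and therefore everywhere. Finally, $\ph^t\Psi=\iota_t\circ(\Psi_t^{-1}\Psi)$ and $\Psi_t^{-1}\Psi\to\id$, which gives (\ref{eq.limits}).
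\end{Pf}

\subsubsection{The model is the whole domain}

By the theorem of Grauert and Remmert \cite{GR}, the finite covering $Y^\circ\to\{Q\neq0\}$ extends uniquely to a finite branched covering $\xi:Y\to\BC^n$ by a connected normal Stein space. The $\BC^*$--action extends to $Y$, and by Riemann's extension theorem so do $a$ and $P$. Likewise $\Psi$ extends to a holomorphic map into $\overline\Om$ from
$$D=\{(y,\sigma)\in Y\times\BC\ :\ \Im\sigma>P(y)\}.$$

\begin{lemma}\label{lem.positive}
$P\gtrsim|\xi|^2$ on $Y$.
\end{lemma}

\begin{Pf}
Let $\mathcal V$ be the space of holomorphic functions on $Y$ with $h(\la\cdot y)=\la^dh(y)$. The maximum of $|h|$ on $\{|\xi|\leq2\}$ is twice that on $\{|\xi|\leq1\}$, so $\mathcal V$ is finite-dimensional by Montel's theorem. Let $\mathcal V_b$ be the subspace of functions bounded on $\{P<1\}$.

For each $t$, the function $t\,f_j\circ z\circ\Psi(\cdot,t+i)$ is bounded and holomorphic on $\{P<1\}$, because $f_j\circ z$ is a polynomial on $\BC^N$. Its $d$th Fourier coefficient under the circle action extends by homogeneity to an element of $\mathcal V_b$. By (\ref{eq.limits}), these coefficients converge to the $j$th component of $a$ on an open set. So this component lies in $\mathcal V_b$. Thus $\xi=\ell a$ is bounded on $\{P<1\}$, and homogeneity gives the claim.
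\end{Pf}

\begin{proposition}\label{prop.global}
The map $\Psi$ is a biholomorphism from $D$ onto $\Om$.
\end{proposition}

\begin{Pf}
Put $\Om^\circ=\Psi(D^\circ)$. By (\ref{eq.limits}), $\delta\circ\ph^t\asymp t^{-2}$ on a ball in $\Om^\circ$. So proposition \ref{prop.rescale} (2) gives $\delta\circ\ph^t\gtrsim t^{-2}$ on every compact $K\subset\Om$. By (\ref{eq.limits}) again,
\begin{equation}\label{eq.height}
\Im\sigma-P\geq c_K>0\qquad\text{on }D^\circ\cap\Psi^{-1}(K).
\end{equation}

By lemma \ref{lem.positive}, $|\xi|^2\lesssim\Im\sigma$ on $D$. So the function $h=Q(\xi)/(\sigma+i)^e$ tends to $0$ as $\sigma\to\infty$. It has no zeros in $D^\circ$. A sequence in $D^\circ$ on which $|h|$ and $\Im\sigma-P$ are bounded below has an accumulation point in $D^\circ$. In view of (\ref{eq.height}), $h\circ\Psi^{-1}$ therefore tends to $0$ at every point of $\Om\cap\partial\Om^\circ$. By Rad\'o's theorem, its extension by zero is holomorphic on $\Om$. Hence $\Om\setminus\Om^\circ$ is a proper analytic subset.

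The function $\sigma\circ\Psi^{-1}$ has values in $\BH$, so it extends holomorphically to $\Om$. Then $\xi\circ\Psi^{-1}$ is locally bounded, and $\Psi^{-1}$ extends to a holomorphic map $\Phi:\Om\to Y\times\BC$. By (\ref{eq.height}), it has values in $D$. By continuity, $\Psi\Phi=\id$ on $\Om$ and $\Phi\Psi=\id$ on $\Psi^{-1}(\Om)$.

It remains to show that $\Psi(D)\subset\Om$. The set $\Psi^{-1}(\Om)$ is invariant under translation of $\sigma$ by $\cH$. So if $\Psi(y,\sigma_0)\in M$, then $\Psi(y,\cdot)$ maps the whole strip $P(y)<\Im\sigma\leq\Im\sigma_0$ into $M$, and it is constant. On the other hand, $t\,w(\Psi(y,\sigma+t))\to-1$ locally uniformly on $D^\circ$, hence on all of $D$ by the maximum principle. This is a contradiction.
\end{Pf}

\noindent{\bf Proof of theorem \ref{thm.main}: }
By proposition \ref{prop.global}, $Y$ is smooth. As $\la\to0$, each orbit $\la\cdot y$ tends to a point of the finite set $\xi^{-1}(0)$. This point is a locally constant function of $y$, so it is a single fixed point $o$.

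Linearize the circle action near $o$. In the resulting coordinates, $\la$ acts by $y_j\mapsto\la^{d_j}y_j$ with integers $d_j>0$. The action extends these coordinates to a biholomorphism $Y\cong\BC^n$. The components of $a$ become weighted homogeneous polynomials of degree $d$.

By lemma \ref{lem.positive}, $P=H(a)$ is positive away from $0$. In particular, for each $j$ some component of $a$ contains a pure power $y_j^{m_j}$, so $d_j/d=1/m_j$. Now (\ref{eq.cayley}) maps $D\cong\Om$ onto a polynomial ellipsoid. $\diamondsuit$

\begin{remark}
The $\mathfrak{sl}_2$--triple is visible at the end. With $\mathcal E=\sum m_j^{-1}y_j\partial_{y_j}$, the complete vector fields
$$Z=\partial_\sigma,\qquad 2\sigma\partial_\sigma+\mathcal E,\qquad\sigma^2\partial_\sigma+\sigma\mathcal E$$
on $D$ span a copy of $\mathfrak{sl}(2,\BR)$, which commutes with the rotation $i\mathcal E$.
\end{remark}

\subsection{Real-analytic boundaries and dimension two}

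Since compact real-analytic boundaries have finite type, we obtain the theorem of \cite{BP98} in all dimensions.

\begin{corollary}\label{cor.analytic}
A bounded domain in $\BC^{n+1}$ with real-analytic boundary and noncompact automorphism group is biholomorphic to a polynomial ellipsoid.
\end{corollary}

For $n=1$, the polynomial $P$ is a multiple of $|z|^{2m}$. So in $\BC^2$ the analyticity assumed in \cite{BP98} can be weakened to finite type.

\begin{corollary}
A smoothly bounded domain of finite type in $\BC^2$ with noncompact automorphism group is biholomorphic to $\{|w|^2+|z|^{2m}<1\}$ for some $m$. In particular, it is pseudoconvex.
\end{corollary}

\begin{thebibliography}{99}

\bibitem{Wong} B.~Wong, ``Characterization of the unit ball in $\BC^n$ by its automorphism group,'' \emph{Invent. Math.} 41 (1977), 253--257.

\bibitem{Rosay} J.-P.~Rosay, ``Sur une caract\'erisation de la boule parmi les domaines de $\BC^n$ par son groupe d'automorphismes,'' \emph{Ann. Inst. Fourier} 29 (1979), 91--97.

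\bibitem{BP89} E.~Bedford and S.~Pinchuk, ``Domains in $\BC^2$ with noncompact groups of holomorphic automorphisms,'' \emph{Math. USSR Sb.} 63 (1989), 141--151.

\bibitem{BP91} E.~Bedford and S.~Pinchuk, ``Domains in $\BC^{n+1}$ with noncompact automorphism group,'' \emph{J. Geom. Anal.} 1 (1991), 165--191.

\bibitem{BP95} E.~Bedford and S.~Pinchuk, ``Convex domains with noncompact automorphism groups,'' \emph{Sb. Math.} 82 (1995), 1--20.

\bibitem{Zimmer} A.~Zimmer, ``The automorphism group and limit set of a bounded domain I: the finite type case,'' \emph{Adv. Math.} 366 (2020).

\bibitem{FIK} S.~Fu, A.~Isaev, and S.~Krantz, ``Reinhardt domains with non-compact automorphism groups,'' \emph{Math. Res. Lett.} 3 (1996), 109--122.

\bibitem{BP98} E.~Bedford and S.~Pinchuk, ``Domains in $\BC^2$ with noncompact automorphism groups,'' \emph{Indiana Univ. Math. J.} 47 (1998), 199--222.

\bibitem{Verma} K.~Verma, ``A characterization of domains in $\BC^2$ with noncompact automorphism group,'' \emph{Math. Ann.} 344 (2009), 645--701.

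\bibitem{CM} A.~\v Cap and K.~Melnick, ``Essential Killing fields of parabolic geometries,'' \emph{Indiana Univ. Math. J.} 62 (2013), 1917--1953.

\bibitem{DA} J.~D'Angelo, ``Real hypersurfaces, orders of contact, and applications,'' \emph{Ann. of Math.} 115 (1982), 615--637.

\bibitem{DF78} K.~Diederich and J.~E.~Forn\ae ss, ``Pseudoconvex domains with real-analytic boundary,'' \emph{Ann. of Math.} 107 (1978), 371--384.

\bibitem{Nar} R.~Narasimhan, \emph{Several Complex Variables}. University of Chicago Press, 1971.

\bibitem{JP} M.~Jarnicki and P.~Pflug, \emph{Extension of Holomorphic Functions}. De Gruyter, 2000.

\bibitem{BER} M.~S.~Baouendi, P.~Ebenfelt, and L.~P.~Rothschild, \emph{Real Submanifolds in Complex Space and Their Mappings}. Princeton University Press, 1999.

\bibitem{IK97} A.~Isaev and S.~Krantz, ``Finitely smooth Reinhardt domains with non-compact automorphism group,'' \emph{Illinois J. Math.} 41 (1997), no.~3.

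\bibitem{IK99} A.~Isaev and S.~Krantz, ``Domains with non-compact automorphism group: a survey,'' \emph{Adv. Math.} 146 (1999), 1--38.

\bibitem{DF77} K.~Diederich and J.~E.~Forn\ae ss, ``Pseudoconvex domains: bounded strictly plurisubharmonic exhaustion functions,'' \emph{Invent. Math.} 39 (1977), 129--141.

\bibitem{Har} P.~Harrington, ``The order of plurisubharmonicity on pseudoconvex domains with Lipschitz boundaries,'' \emph{Math. Res. Lett.} 15 (2008), 485--490.

\bibitem{Edi} A.~Edigarian, ``Kobayashi completeness of pseudoconvex domains: finite type and a smooth counterexample,'' arXiv:2610.28833, 2026.

\bibitem{Cat} D.~Catlin, ``Subelliptic estimates for the $\bar\partial$--Neumann problem on pseudoconvex domains,'' \emph{Ann. of Math.} 126 (1987), 131--191.

\bibitem{BL} S.~Bell and E.~Ligocka, ``A simplification and extension of Fefferman's theorem on biholomorphic mappings,'' \emph{Invent. Math.} 57 (1980), 283--289.

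\bibitem{Lem} L.~Lempert, ``La m\'etrique de Kobayashi et la repr\'esentation des domaines sur la boule,'' \emph{Bull. Soc. Math. France} 109 (1981), 427--474.

\bibitem{Web} S.~Webster, ``On the mapping problem for algebraic real hypersurfaces,'' \emph{Invent. Math.} 43 (1977), 53--68.

\bibitem{DW} K.~Diederich and S.~Webster, ``A reflection principle for degenerate real hypersurfaces,'' \emph{Duke Math. J.} 47 (1980), 835--843.

\bibitem{GR} H.~Grauert and R.~Remmert, ``Komplexe R\"aume,'' \emph{Math. Ann.} 136 (1958), 245--318.

\end{thebibliography}

\end{document}
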